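# From small to large black holes: two complex saddles at all charges of order N²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unrefined superconformal index of $\mathcal N=4$ SYM reproduces the entropy of the Gutowski–Reall black hole at all charges of order $N^2$, for $N$ not divisible by 3. This includes the small black holes of negative specific heat. The coefficients obey a two-saddle formula with explicit amplitude and an error smaller by $N^{-2}$. No assumption is made about unknown saddles. At this point in fugacity space, the Bethe equations say that an elliptic curve maps to a member of the Hesse pencil. This gives an exact expansion of the index over subgroups of order $N,N-3,N-6,\dots$, and we bound every term.

## 1 Introduction and summary

The entropy of supersymmetric AdS$_5$ black holes [2] is the Legendre transform of one complex contribution to the superconformal index [3]. To conclude that the index counts the black hole, one must also show that all other contributions are smaller.

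Cabo-Bizet [1] compared the known $(m,n)$ saddles by the Picard–Lefschetz method. He found that two of them dominate the others at charges of order $N^2$. Two issues remained open:

1. The configurations that contribute were not classified.
2. The contributions missing from the list were not bounded.

We settle both when $3\nmid N$, which we assume throughout. This covers the large prime ranks considered in [1].

### 1.1 The index as a matrix integral

Put $e(u)=e^{2\pi iu}$, $\tau_2=\operatorname{Im}\tau$, $\delta=\tau/3$, $x=e(\delta)$ and $q=x^3$. Let $\theta(z)=(z;q)_\infty(q/z;q)_\infty$, and let $\Gamma$ be the elliptic gamma function with both nomes equal to $q$. The $U(N)$ index is [4]

$$\mathcal I_N=\sum_\ell d_N(\ell)x^\ell=\frac1{N!}\int_{[0,1]^{N-1}}Z\,du,\qquad Z=\mathcal I_1^N\prod_{i<l}\Phi(u_i-u_l),\qquad u_N=0,$$

$$\Phi(u)=\frac{\Gamma(x^2z)^3\,\Gamma(x^2/z)^3}{\Gamma(z)\,\Gamma(1/z)},\qquad z=e(u),\qquad \mathcal I_1=(q;q)_\infty^2\Gamma(x^2)^3 .$$

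The $SU(N)$ index is $\mathcal I_N/\mathcal I_1$.

### 1.2 The exact expansion

Let $L=\mathbb Z+\tau\mathbb Z$ and $E=\mathbb C/L$. Each $\omega=m\tau+n\in L$ gives a character $e_\omega(u)=e(\operatorname{Im}(\bar\omega u)/\tau_2)$ of $E$. A subgroup $\Lambda\subset E$ of order $\nu$ has an annihilator $\Lambda^\perp\subset L$, whose integer coordinates we keep fixed as $\tau$ varies. With $\chi_3$ the nontrivial character mod 3, define

$$c_0=\frac{8\pi\tau_2}{27},\qquad \hat B(\omega)=-\frac{3\sqrt3}{4\pi^2}\chi_3(n)\frac{\tau_2\operatorname{Re}\omega}{|\omega|^4},$$

$$\mathcal B_\Lambda=\nu^2\sum_{\omega\in\Lambda^\perp\setminus0}\hat B(\omega),\qquad Y_\Lambda=\max_{\omega\in\Lambda^\perp\setminus 0}\frac{\nu\tau_2}{|\omega|^2}.$$

**Theorem 1.** *There are holomorphic functions $J_\Lambda(\tau)$, defined by residues in section 4.1, such that*

$$\mathcal I_N=\sum_{k\ge0}\ \sum_{|\Lambda|=N-3k}J_\Lambda$$

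*and, with an absolute constant $C$,*

$$\log|J_\Lambda|\le c_0N^2+\mathcal B_\Lambda+CN\big(Y_\Lambda+\log(N+\tau_2+\tau_2^{-1})\big).\tag{1.1}$$

The terms with $k=0$ come from the Hong–Liu solutions [6]. The others contain, in addition, $k$ triples of eigenvalues $\{v,v\pm\delta\}$.

### 1.3 The microcanonical index at large N

The Gutowski–Reall charge and entropy are parametrized by $\mu>0$:

$$\ell=3N^2\mu(1+\mu)^2,\qquad S=\pi N^2\mu^{3/2}\sqrt{1+3\mu/4}.$$

Set

$$\mathcal F(w)=8\Big(1+\frac{9\ell}{4N^2}\Big)w+\frac6w+\frac1{w^2},\qquad w_*=\frac{-1+3i\sqrt{\mu/(4+3\mu)}}{2(1+3\mu)} .$$

Substitution gives $\mathcal F'(w_*)=0$ and $\frac{\pi N^2}{27}\operatorname{Im}\mathcal F(w_*)=S$. Let $b(x)=\prod_{j\ge1}(1-x^j)^3/(1-x^{3j})$ and $\tilde x_*=e\big((1-1/w_*)/3\big)$.

**Theorem 2.** *There are real numbers $\phi_N$, independent of $\ell$, such that as $N\to\infty$ with $3\nmid N$,*

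$$d_N(\ell)=2\operatorname{Re}\left[\frac{w_*\,e^{i\phi_N}\,e(\ell/3)}{b(\tilde x_*)^2\sqrt{2w_*+1}}\;e^{-\frac{\pi i}{27}N^2\mathcal F(w_*)}\right]+O\big(N^{-2}e^{S}\big),$$

*uniformly for $\ell/N^2$ in any compact subset of $(0,\infty)$. For $SU(N)$, divide the bracket by $\mathcal I_1$ evaluated at $\tau=w_*-1$.*

When $\ell$ increases by one, the phase advances by $\frac{2\pi}3(1-\operatorname{Re}w_*)+o(1)$. This lies strictly between $2\pi/3$ and $\pi$, so

$$\log\max\big(|d_N(\ell)|,|d_N(\ell+1)|\big)=S+O(1).$$

The range includes $\mu<(\sqrt3-1)/3$, where $S$ is convex in $\ell$ and the specific heat is negative.

### 1.4 Relation to other approaches

We use the Bethe Ansatz formula of [5] and reprove it in a twisted form. We do not use the equivariant formula of [1]. The doubly periodic modulus of the integrand is that of Cabo-Bizet and Murthy [7]. The cancellation of poles in section 2.1 is in the spirit of Baxter's TQ relation.

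Continuous families of Bethe roots exist and contribute [8]. They have been evaluated or solved at low rank [9, 10]. Their role at large $N$ is listed as unknown in [11], where dominance of the basic solution is assumed. The contribution of that solution was computed in [12], and we rederive the part we need.

The oscillations were observed numerically in [14], and Cardy-like expansions at fixed $N$ are in [15]. Small black holes were obtained from particular saddles in [13], without a bound on the rest of the integral.

### 1.5 Final comments

We do not treat $3\mid N$, where maps to singular cubics also occur, or charges $\ell=o(N^2)$. The terms with $k\ge1$ are bounded but not evaluated in closed form, and we do not compute $\phi_N$.

Section 2 proves the twisted Bethe formula, section 3 classifies its roots, and section 4 proves Theorem 1. Section 5 sharpens the bounds near rational $\tau$, and section 6 proves Theorem 2.

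## 2 A twisted Bethe formula

### 2.1 The Bethe operators and the Hesse pencil

From $\Gamma(qz)=\theta(z)\Gamma(z)$ we get

$$g(u):=\frac{\Phi(u+\tau)}{\Phi(u)}=-z\frac{\theta(x^2z)^3}{\theta(xz)^3}=\frac{\gamma(u-\delta)}{\gamma(u+\delta)}.\tag{2.1}$$

Here $\gamma$ is an elliptic function with divisor $2[0]-[\delta]-[-\delta]$, scaled so that $\gamma(u-\delta)\gamma(u)\gamma(u+\delta)=1$. The Bethe operators are $Q_i=\prod_{l\ne i}g(u_i-u_l)$. For $j\in\mathbb Z_3$ define

$$A_j(v)=\prod_i\gamma(v+j\delta-u_i),\qquad A_0A_1A_2=1 .$$

We view the eigenvalues on $E'=E/\langle\delta\rangle$. After choosing a local lift, $u_i$ has *colour* $j$ at $v$ if $u_i=v+j\delta$. At such a point $A_j$ has a double zero, while $A_{j+1}$ and $A_{j-1}$ have simple poles. We call the first residue $\rho_i$; the second is then $-\rho_iQ_i$.

The equations $Q_i=1$ therefore say that $A_0+A_1+A_2$ is a constant $\psi$. Equivalently, $\mathbf A=(A_0:A_1:A_2:1)$ maps $E$ to

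$$\mathcal C_\psi=\{A_0A_1A_2=W^3,\ A_0+A_1+A_2=\psi W\}\subset\mathbb P^3 .$$

This curve is a quotient of the Hesse cubic, with $j$-invariant $\psi^3(\psi^3-24)^3/(\psi^3-27)$. Its points at infinity are $P_j=\{A_j=W=0\}$. When it is smooth, cyclic permutation of the $A_j$ is a translation of order 3.

We also need $|Z|$. Let $h(u)=\operatorname{Im}u/\tau_2$, and let $G=-\sum_{\omega\neq0}\tau_2e_\omega/(2\pi|\omega|^2)$ be the Green function of $E$. The function $\log|\Phi|-h\log|g|-\log|\gamma|$ is continuous and doubly periodic. Its Laplacian is $-2\tau_2^{-1}\partial_{\operatorname{Im}u}\log|g|$, where $\log|g|=3G(u-\delta)-3G(u+\delta)$. Jensen's formula on horizontal circles gives it the mean $2c_0$. It therefore equals $2c_0+2B$, with $B=\sum_{\omega\ne0}\hat B(\omega)e_\omega$.

Multiplying over pairs and using $\Phi(u)\sim(2\pi u\,\mathcal I_1)^2$ as $u\to0$, we get

$$|Z|=\exp\Big(c_0N^2+\sum_{i,l}B(u_i-u_l)\Big)\prod_i\frac{|Q_i|^{h(u_i)}}{2\pi|\rho_i|}.\tag{2.2}$$

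### 2.2 Splitting the poles

For each pair $\{i,l\}$, replace the three fugacities $x^2$ by $e(\Delta_a^{il})$, where $\Delta^{il}_a=2\delta+t\xi^{il}_a$. The $\xi$ are generic subject to $\sum_a\xi_a^{il}=0$. The multiplier $g_{il}$ remains elliptic, with poles at the $\Delta_a^{il}$ and $g_{il}(-u)=1/g_{il}(u)$.

Call the divisors $u_i-u_l\equiv\Delta_a^{il}$ *bonds*. For small $t\ne0$, the bonds through any point form a forest on $\{1,\dots,N\}$.

We also insert $F=\prod_{i<N}\theta(e(u_i+s_i))/\theta(e(u_i))$, whose poles cancel against zeros of $Z$. Take $|s_i|<1/(8N^2)$ and put $s_N=-\sum_{i<N}s_i$. The resulting integral $\mathcal I(t,s)$ is holomorphic, and $\mathcal I(0,0)=\mathcal I_N$.

A *root* is a point off the bonds with $Q_i=e(s_i)$. Substituting $s_i=\log Q_i/2\pi i$ in $ZF\,du/N!$ gives a single-valued holomorphic form $\Omega$. The *contribution* of a root is the Grothendieck residue of $(2\pi i)^{N-1}\Omega/\prod_{i<N}f_i$, where $f_i=1-Q_ie(-s_i)$.

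**Lemma 1.** *For small $t\neq0$, the map $Q$ to $(\mathbb C^*)^{N-1}$ is proper and finite, and $\mathcal I(t,s)$ is the sum of the contributions of the roots.*

*Proof.* A nonempty forest has a leaf $i\ne N$, and there $Q_i=0$ or $\infty$. This gives properness. The fibres are finite because the complement of the bonds is affine.

Let $\vartheta$ be a smooth step function rising from 0 to 1 in $|h|<0.1$. Put $\Theta_i=\vartheta(u_i)-1+1/f_i$ on $-0.2<h(u_i)<0.85$. Then $ZF\prod\Theta_i$ descends to $E^{N-1}$. It is smooth away from the divisors $f_i=0$, because on a bond the factor $1/f_i$ of the upper eigenvalue cancels the pole of $Z$.

Let $\chi_i$ be smooth and equal to 1 near the divisor $f_i=0$. By Stokes' theorem, $\int ZF\,du\wedge\bigwedge\bar\partial(\chi_i\Theta_i)$, with derivatives taken off these divisors, does not depend on the $\chi_i$. Taking $\chi_i\equiv1$ gives the original integral. Shrinking the supports gives the residues. ∎

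Let $U$ be a union of components of the preimage of a polydisc of twists. The contribution of $U$ is, up to sign, the push-forward of $\Omega$. It is holomorphic in the parameters. By Cauchy–Schwarz, its value at the centre is at most $\|\Omega\|_{L^2(U)}$ times a constant depending only on $N$ and the polydisc.

The derivation of (2.2) now gives

$$\log|\Phi_{il}|-h\log|g_{il}|=2G(u)-\sum_{a,\pm}\big(1-h(\Delta_a^{il})\big)G(u\pm\Delta^{il}_a)+\tilde B(u),\tag{2.3}$$

where $\tilde B$ has mean $O(\tau_2)$ and Fourier coefficients $O(\tau_2|\operatorname{Re}\omega|/|\omega|^4)$. Each bond thus carries the exponent $-\frac13+O(t)$.

Since $|Q_i|\asymp1$ on $U$, we may *reweight* $|\Omega|$ by $\prod|Q_i|^{\kappa_i}$ with $|\kappa_i|\le\kappa<\frac13$. For small $t$ the bond exponents stay above $-1$. The bonds cross normally, so the reweighted density is locally square integrable.

### 2.3 Removing the splitting

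Consider a sequence of roots, passing to subsequences freely. A *cluster* is a set $K$ of eigenvalues on $E'$ for which $\operatorname{diam}K+|t|$ is negligible compared with both 1 and the distance to the other eigenvalues. If $k_j$ members have colour $j$, its *charge* is $\alpha=(3k_j-|K|)_j$. Put $s_K=\sum_{i\in K}s_i$.

Internal factors cancel in $\prod_{i\in K}Q_i$, so

$$e(s_K)=(1+o(1))\prod_j\big(A^{\rm out}_{j-1}/A^{\rm out}_{j+1}\big)^{k_j},\tag{2.4}$$

where $A^{\rm out}$ omits $K$ and is evaluated at $K$. A neutral cluster therefore has $s_K\to0$. Taking moduli shows that the field $a=(\log|A_j|)_j$ obeys $\alpha\wedge a=O(1)$ on a circle isolating $K$. Here $\wedge$ is the area form of the plane $\sum a_j=0$.

Call $K$ *outward* if $\alpha\neq0$ and the field at distance $\asymp\operatorname{diam}K$ runs to infinity along $-\mathbb R_+\alpha$, up to a bounded error. If also $t=o(\operatorname{diam}K)$, then $K$ splits into at least two clusters $K_l$ at distances $\asymp\operatorname{diam}K$. In the limit,

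$$\alpha(K_l)=w_l\,\alpha,\qquad\sum w_l=1,\qquad s_{K_l}=w_l\,s_K .\tag{2.5}$$

The first relation follows from $\alpha(K_l)\wedge a=O(1)$. The last follows from (2.4), because by (2.1) the mutual factors of nearby clusters with parallel charges tend to $\pm1$. Every $K_l$ with $w_l>0$ is outward or a singleton, so this descent can be repeated.

**Lemma 2.** *Let $t=0$, and let $s_1,\dots,s_{N-1}$ lie in an open half-plane whose boundary contains $0$. Then the conclusions of Lemma 1 hold over these twists.*

*Proof.* Suppose that two colours collide, and let $K$ consist of all eigenvalues tending to that point. If $K$ is neutral then $s_K=0$, so $K$ is everything and $3\mid N$. Hence $K$ is outward. There are three cases.

- If $N\notin K$, every $w_l$ in the descent is positive. All members then have the same colour, a contradiction.
- If $K$ is everything, (2.5) gives $s_{K_l}=0$, a contradiction.
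- Otherwise the branch containing $N$ has $w_l>1$ at every step. This is impossible, since the charge of a singleton is primitive in the lattice of charges.

This proves properness. By continuity, it now suffices to prove the formula on a polydisc of twists that avoids the finitely many relations (2.5).

Let $t\to0$ over such a polydisc. Outward clusters cannot split, so every collapsing set of mixed colours is charged and has diameter $O(t)$. Rescale it by $t$, and reweight colour $j$ by $\kappa\operatorname{sgn}(k_{j-1}-k_{j+1})$. By (2.3), its factor in $\|\Omega\|_{L^2}$ is $|t|$ to the power

$$\tfrac12\sum_{j<l}(k_j-k_l)^2-1+3\kappa\sum_jk_j|k_{j-1}-k_{j+1}|-(k_0-1)\mathbf 1_{N\in K},$$

where $u_N$ has colour 0. The first term is at least 1. The second sum is at least $\max(1,k_0)$, as one sees by treating $k_1\ne k_2$ and $k_1=k_2$ separately. The power is thus positive for $\kappa$ near $\frac13$, and the collapsing roots contribute $o(1)$. ∎

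## 3 The roots that contribute

In this section $t=0$, $s_i=s$ for all $i<N$, and $\lambda=e(s)$. Let $R\ge N+\tau_2+\tau_2^{-1}$, and write $X\lesssim Y$ for $X\le R^CY$. Fix an absolute constant $C_1$ much larger than the constants $C$ of this section, and take

$$\varsigma=R^{-C_1},\qquad0<|s|\le\varsigma^{10},\qquad\eta=|s|^{1000}.$$

Write $|v|$ for the distance to $0$ on $E'$. For $i<N$, let $d_i$ be the least of $R^{-2}$, $|u_i|$, and the distance from $u_i$ to eigenvalues of other colours. Define $\mathcal R$ as the set of configurations of distinct points of $E'$ with

$$|f_i|\le m_i:=\min\Big(\eta^2,\ \frac{\eta\,d_i}{|\rho_i||u_i|}\Big)\qquad(i<N).$$

Section 4.1 shows that only roots in the closure of $\mathcal R$ contribute.

### 3.1 An almost constant function

The Fubini–Study speed of $\mathbf A$ satisfies

$$\int_{E'}\frac{|\mathbf A'(w)|}{|v-w|}\,d^2w\lesssim1\quad\text{for all }v.\tag{3.1}$$

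Indeed $\int|\mathbf A'|^2=O(N)$, so each dyadic annulus about $v$ contributes $O(\sqrt N)$. All but $O(N\log R)$ annuli lie deep inside one of at most $N+1$ rings without eigenvalues. In such a ring each ratio of coordinates is a monomial, up to geometrically decaying errors, and the whole ring contributes $O(1)$.

Let $\chi_j$ be cyclically permuted bump functions on $\mathbb P^3$, with disjoint supports and equal to 1 near $P_j$. Put

$$H=\sum_jA_j+(\lambda-1)\sum_j\chi_j(\mathbf A)A_{j+1}.$$

This function on $E'$ has simple poles with residues $r_i=\rho_i(\lambda-Q_i)$. For $i<N$ we have $|r_i|\le2\eta d_i/|u_i|$.

Away from the $P_j$ we have $\max|A_j|\le C(1+|H|)$. Hence $|\bar\partial H|\le C|s|(1+|H|)|\mathbf A'|$ off the poles. Let $\psi$ be the mean of $H$, and let $\mathsf k(v)\sim1/v$ be the Cauchy kernel of $E'$. By (3.1), the integral term of the Cauchy–Pompeiu formula can be absorbed, which gives

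$$\Big|H-\psi-\sum r_i\mathsf k(v-u_i)\Big|\lesssim|s|\Big(1+|\psi|+\sum\frac{|r_i|}{|v-u_i|}\Big).\tag{3.2}$$

Integrating $\bar\partial H$ over $E'$ then gives $|r_N|\lesssim|s|(1+|\psi|)$.

For the rest of the section assume

$$|\psi|\le R,\qquad|\psi^3-27|\ge1/R.\tag{3.3}$$

Call $v$ *free* if $|v-u_i|\ge\varsigma d_i$ for all $i<N$. At free points,

$$|H-\psi-r_N/v|\lesssim|s|+\big(|s r_N|+\eta/\varsigma\big)/|v|.\tag{3.4}$$

Now take $u_i$ of colour 0, with $i<N$ and $|r_N|+|u_i|\ge|s|^{100}$. Put $y=1/A_1$, $Q=-A_2/A_1$ and $H_i=\psi+r_N/u_i$. Some circle about $u_i$ of radius $\asymp\sqrt\varsigma\,d_i$ is free. Inside it, $y$ and $A_0=-y^2/Q$ are holomorphic and vanish at $u_i$, and $|Q-1|\lesssim\sqrt\varsigma$. On it,

$$H=(1+O(s))A_0+O(R^C\sqrt\varsigma)/y,\qquad|H-H_i|\le(1+|H_i|)/10 .$$

If $H_i$ is bounded, so is $y$. If $H_i$ is large, then either $|y|\le1/|H_i|$ on the whole circle or $A_0\approx H_i$ on the whole circle. Rouché's theorem excludes the second case. The Schwarz lemma now gives

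$$|y(v)|\le\frac{C|v-u_i|}{\sqrt\varsigma\,d_i(1+|H_i|)},\qquad\text{hence}\qquad|\rho_i|\,m_i\ge\eta^3\frac{d_i}{|u_i|}.\tag{3.5}$$

### 3.2 Cosets and triples

Let $\varrho=(|r_N|+|s|^{100})/\varsigma$. By (3.4) and (3.5), $\mathbf A(v)$ lies within $R^C\sqrt\varsigma$ of $\mathcal C_\psi$ for all $|v|\ge\varrho$. The geometric constants of $\mathcal C_\psi$ are polynomial in $R$, by (3.3) and the Łojasiewicz inequality for this fixed algebraic family.

Project $\mathbf A$ to the nearest point of $\mathcal C_\psi$, and let $\varphi$ be the flat coordinate of the image. Then $|\bar\partial\varphi|\lesssim\sqrt\varsigma\,|\mathbf A'|$. The form $d\varphi$ is defined on $E'$ minus a disc, so it has no period around that disc. By the area bound, $\varphi$ oscillates by $\lesssim1$ on some circle $|v|\asymp\varrho$.

Subtract the real-linear function with the same periods, and apply Cauchy–Pompeiu with (3.1). For $|v|\ge\varrho/\varsigma$ this gives

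$$\varphi=c_1v+c_2\bar v+c_3+O(R^C\sqrt\varsigma),\qquad|c_1|\lesssim1,\quad|c_2|\lesssim\sqrt\varsigma.\tag{3.6}$$

The linear part sends $\delta$ to a point of order 3, so $|c_1|\gtrsim1$. It is therefore a nearly conformal covering $E\to\mathcal C_\psi$, with a finite kernel $\Lambda$ of some order $\nu$. This has three consequences.

**Shape.** Compare the winding numbers of the $A_j$ with those of the covering. Up to displacements $O(\varsigma^{1/4})$, the eigenvalues form a coset of $\Lambda$ together with $k$ triples at $0$. Thus $N=\nu+3k$.

**Action.** The function $B$ is $\frac12$-Hölder with constant $\lesssim1$, and $\sum_jB(u+j\delta)=0$. Hence $\sum B(u_i-u_l)=\mathcal B_\Lambda+O(1)$.

**Isolation.** The reduced modulus of $E/\Lambda$ has imaginary part $Y_\Lambda$. The $j$-invariant then gives $|\psi|+|\psi^3-27|^{-1}\le e^{C_0Y_\Lambda}$ with $C_0$ absolute. Take

$$R\ge R_\Lambda:=(N+\tau_2+\tau_2^{-1})e^{C_0Y_\Lambda}.$$

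Then (3.3) holds with room to spare. The set $\mathcal R_\Lambda$ of configurations with kernel $\Lambda$ is thus open and closed in $\mathcal R$. The same holds for the closures, since $\psi$ and $\Lambda$ extend continuously to collisions of equal colours.

### 3.3 No tight clusters

We use Weil reciprocity on a disc $D$ [17]. If $Q$ has winding number zero on $\partial D$, the product of the tame symbols of $(Q,y)$ in $D$ is $\exp\frac1{2\pi i}\oint\log Q\,d\log y$. At an eigenvalue of any colour the symbol is $\pm Q_i$.

Suppose that $|Q/Q_*-1|\le\epsilon\le|s|$ on $\partial D$ for a constant $Q_*$, and that $\partial D$ avoids the eigenvalues by a relative margin $\gtrsim1$. Then $k_1=k_2$, the winding number of $y$ is $k_0-k_1$, and

$$\prod_{u_i\in D}Q_i=\pm Q_*^{\,k_0-k_1}\big(1+O(R^C\epsilon)\big).\tag{3.7}$$

**(a) We have $|r_N|>|s|^{100}$, so (3.5) holds for all $i<N$.**

Otherwise, by (3.6), $\mathbf A$ stays near one point of $\mathcal C_\psi$ on the ring $|s|^{90}<|v|<|s|$. After relabelling colours, $y$ and $Q^{\pm1}$ are holomorphic and $\lesssim1$ there. They are therefore constant up to $|s|^{30}$ on a free circle of radius $\asymp|s|^{45}$.

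If $|y|>|s|^{10}$ somewhere on this circle, then $k_0=k_1$. If not, $H=A_0+(\lambda-Q)/y$ gives $Q=\lambda+O(s^9)$. In both cases (3.7) gives $\lambda^{3k_1-N}=\pm1+O(s^2)$. This is false because $3\nmid N$.

**(b) A set $K$ of mixed colours with $N\notin K$ cannot be isolated by an empty ring of ratio $1/\eta$ and outer radius below $R^{-2}$.**

On the logarithmic middle third of such a ring, the points are free, $1+|H|$ is constant up to a bounded factor, and the $A_j$ are nearly monomials. By (2.4), $K$ is charged and the field moves along $\mathbb R\alpha$ up to $O(1)$. So $\max|A_j|$ varies by a factor of at least $c\eta^{-1/6}$.

Since $\max|A_j|\ge c(1+|H|)$ everywhere, some circle has $\max|A_j|\ge c\eta^{-1/6}(1+|H|)$. There $\mathbf A$ is near a point at infinity, say $P_0$, and $Q=\lambda+O(\eta^{1/6})$. Now (3.7) forces $k_1=k_2=0$, a contradiction.

**(c) The same holds for a set of one colour that contains $N$ and another index $i$.**

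Indeed, $Q$ would be constant on it up to $R^C\eta$. But $Q_i\approx\lambda$ and $Q_N\approx\lambda^{1-N}$.

## 4 The size of each contribution

From now on constants may depend on $C_1$.

### 4.1 Proof of Theorem 1

Let $J_\Lambda(s)$ be the contribution of the roots in $\overline{\mathcal R}_\Lambda$. Let $\chi$ decrease smoothly from 1 on $[0,\frac12]$ to 0 on $[1,\infty)$. We claim that

$$J_\Lambda(s)=\pm\int_{\mathcal R_\Lambda}\Omega\wedge\bigwedge_{i<N}\frac{\bar\partial\chi(|f_i|/m_i)}{f_i}.\tag{4.1}$$

The right side averages $\int\Omega/\prod f_i$ over the chains $|f_i|=c_im_i$. Shrink the $c_i$ until the chains lie near the roots, and then interpolate from $m_i$ to 1. The result is the usual residue cycles.

The chains avoid the bonds by Lemma 2, but they may reach a diagonal $u_i=u_l$. No boundary term arises there. Both $Z$ and $\prod m_i$ vanish like the squared Vandermonde determinant, so the form is bounded. In a subanalytic family of chains, the part within $\epsilon$ of a diagonal has $\int|du|=O(\epsilon)$. The same deformation shows that roots outside $\overline{\mathcal R}$ contribute nothing.

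It follows that $J_\Lambda(s)$ is holomorphic in $\tau$ and in small $s\ne0$. We define

$$J_\Lambda=\oint J_\Lambda(s)\,\frac{ds}{2\pi is}.$$

**Completeness.** Fix $\tau$, let $s\to0$, and take a limit of configurations in $\mathcal R$. The limiting $A_j$ are nonconstant because $3\nmid N$. By (3.2), $\psi$ stays bounded and $\sum A_j\equiv\psi$ in the limit.

If $\psi^3=27$, then $\mathcal C_\psi$ is rational, and the pull-backs of $P_0$ and $P_1$ are linearly equivalent. These divisors differ by a translation by $\delta$, and their degree is congruent to $N$ mod 3. This contradicts Abel's theorem.

So (3.3) holds for large $R$ and small $s$, and the limits are exact cosets plus triples. Therefore $\mathcal I(0,s)=\sum_\Lambda J_\Lambda(s)$, and the expansion follows.

**The bound.** Take $R=R_\Lambda$ and $|s|=\varsigma^{10}$. Write $\|u\|$ for the distance to 0 on $E$. By (2.2), (3.5) and (a), the coefficient of $\Omega/\prod f_i$ in (4.1) is at most

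$$R^{CN}e^{c_0N^2+\mathcal B_\Lambda}\,\Pi,\qquad\Pi=\prod_{i<N}\frac{|u_i|}{d_i\|u_i\|}.$$

Use the edges $e_l$ of a minimal spanning tree on $E'$ as coordinates, and let the shortest have length $\asymp2^{-j}$. We claim that

$$\Pi\prod|e_l|\le R^{CN}2^{-j}.\tag{4.2}$$

At each scale $\epsilon<R^{-3}$, link the eigenvalues that are closer than $\epsilon$. Up to $O(N\log R)$, the logarithm of the left side is $-\int\sum_Kn_K\,d\epsilon/\epsilon$. The sum runs over linked components with $|K|\ge2$, and the exponents satisfy:

| | $N\notin K$ | $N\in K$ |
|---|---|---|
| one colour | $n_K\ge1$ | $n_K\ge0$ |
| mixed colours | $n_K\ge-1$ | $n_K\ge1$ |

At most $N$ such components ever occur. By (b) and (c), each one with $n_K<1$ survives for a logarithmic time $O(\log R)$. This proves (4.2).

Fix the dyadic sizes of the edges, and cover that region by $R^{CN}$ polydiscs of radii $R^{-C}|e_l|$. On the double of each polydisc, $|f_i|/m_i$ agrees piecewise with the moduli of $\lesssim1$ holomorphic functions $p_i$. These satisfy $\log^+|p_i|\lesssim1+|j|$.

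We use the Chern–Levine–Nirenberg inequality [16]. For plurisubharmonic $0\le\phi_i\le T$ on a polydisc in $\mathbb C^n$, the mass of $\bigwedge_{i\le n}dd^c\phi_i$ on the half-size polydisc is at most $(Cn^4T)^n$. The dependence on $n$ comes from the usual proof with $n$ nested cutoffs.

Apply it to $\phi_i=\log(1+|p_i|^2)$ and use Cauchy–Schwarz:

$$\int_{|p_i|\le1}|\det\partial p|\le\big(R^C(1+|j|)\big)^N\prod|e_l| .$$

Combine this with (4.2), and sum over trees and dyadic sizes. Since $\sum_j(|j|+C\log R)^{2N}2^{-j}\le R^{CN}$, we obtain (1.1). ∎

### 4.2 The black hole family

Suppose that $\omega$ is primitive in $\Lambda^\perp$ and $Y=\nu\tau_2/|\omega|^2\ge1$. Then $Y=Y_\Lambda$. Summing $\hat B$ along rows parallel to $\omega$, with $L(3,\chi_3)=4\pi^3/(81\sqrt3)$, gives

$$\mathcal B_\Lambda=-\frac{2\pi}{27}\chi_3(n)\,\nu^2\frac{\tau_2\operatorname{Re}\omega}{|\omega|^4}+O(|\omega|/\tau_2).\tag{4.3}$$

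Now take $\omega=\tau+1$, so that $\Lambda=\langle\omega/\nu\rangle$. Assume that $N$ is large and $Y\ge\sqrt N$. In the coordinate $u/\omega$, formula (2.1) holds with $\tilde x=e(\tau/3\omega)$ in place of $x$. Thus

$$z\partial_z\log g=1+\sum_{l\ge1}\beta_l(z^l+z^{-l}),\qquad1-\beta_l=\frac{(1-\tilde x^l)^3}{1-\tilde x^{3l}}.$$

On a coset of $\Lambda$, the matrix $\partial_l\log Q_i/2\pi i$ is circulant. Apart from the zero mode, its eigenvalues are $\frac\nu\omega\big(1-\beta_{\min(l,\nu-l)}+O(e^{-Y})\big)$. After deleting one row and column, its inverse is $\lesssim1$ and its determinant is

$$\mathcal D=\omega^{1-\nu}\nu^{\nu-2}b(\tilde x)^2\big(1+O(e^{-Y/2})\big).$$

The Green function of $E/\Lambda$ gives $2\pi|\rho_i|=\frac{|\omega|}\nu e^{2\pi Y/9}(1+O(e^{-Y}))$. Hence

$$\mathcal W_\nu:=\frac{e^{\mathcal B_\Lambda}}{\nu\,|2\pi\rho_i|^\nu|\mathcal D|}=\frac{\nu\,e^{\mathcal B_\Lambda-2\pi\nu Y/9}}{|\omega\,b(\tilde x)^2|}\big(1+O(e^{-Y/2})\big).$$

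For $k=0$ there are $(N-1)!$ nondegenerate roots with equal contributions, so $|J_\Lambda|=e^{c_0N^2}\mathcal W_N$. On compact sets of $\tau$ the error in (4.3) is $O(e^{-cN})$. This follows from Poisson summation, since $\chi_3$ has mean zero along each row. A holomorphic function is fixed by its modulus up to a constant phase, so

$$J_\Lambda=\frac{Ne^{i\phi'_N}}{\omega\,b(\tilde x)^2}\exp\Big(-\frac{\pi iN^2}{27}\frac{(2\omega+1)^3}{\omega^2}\Big)\big(1+O(e^{-cN})\big).\tag{4.4}$$

For $k\ge1$, call *outer* the $\nu-1$ eigenvalues near coset points other than the one closest to 0. They have $m_i=\eta^2$. Their $\rho_i$ and their Jacobian block are those of the exact coset, up to errors $R^C\varsigma^{1/4}$. Their factors in $F$ are $1+O(R^Cs)$.

We may therefore use their $f_i$ as coordinates in (4.1), where each integrates to $2\pi$ in modulus. Their labellings are compensated by $1/N!$. The argument of section 4.1, applied to the remaining $3k$ variables, gives

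$$|J_\Lambda|\le R_\Lambda^{Ck}\,e^{c_0N^2}\,\mathcal W_\nu.\tag{4.5}$$

## 5 The behaviour near rational points

### 5.1 The cost of a triple

Let $\omega=m\tau+n$ with $m\ne0$ and $n\equiv1\bmod3$. Let $J_{\omega,\nu}$ be the sum of $J_\Lambda$ over the subgroups of order $\nu=N-3k$ for which $\omega$ is primitive in $\Lambda^\perp$. Put $M=\nu+2k=N-k$.

**Lemma 3.** *At fixed $N$, as $\tau\to-n/m$ vertically, $\log|J_{\omega,\nu}|\le-\frac{2\pi}9MY+o(Y)$.*

*Proof.* Write $\omega=p\omega_0$ with $\omega_0$ primitive in $L$. Measure distances and $t$ in units of $|\omega_0|$. Then $E$ is a closed cylinder of length $T=\tau_2/|\omega_0|^2\to\infty$. Define the position $\sigma\in\mathbb R/\mathbb Z$ by $e_{\omega_0}(u)=e(\sigma)$, so that $\sigma(\delta)=\pm\frac13$. With $B_2$ the periodic Bernoulli function,

$$G=-\pi TB_2(\sigma)+\log\min(1,\|u\|)+O(1).$$

The coefficient of $T$ in the field $a$ is a closed polygon $\mathsf a(\sigma)$, which we call the profile. Its kinks are $2\pi$ times the charges.

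For a coset counted in $J_{\omega,\nu}$, the profile runs $p$ times around the triangle $\max_j\mathsf a_j=\mathsf M$, where $\mathsf MT=2\pi Y/9$. The eigenvalues of colour 0 sit at the corner $(-2,1,1)\mathsf M$.

*Step 1: the triangle is isolated.* Take a limit of roots, and multiply the Bethe equations over the eigenvalues with the same limiting position on $E'$. This gives $\mathsf a\wedge\mathsf a''=0$, so $\mathsf a\wedge\mathsf a'$ is constant.

If the constant is nonzero, each vertex is determined by it and the two adjacent slopes. The total length in $\sigma$ then fixes the constant. The slopes range over a finite set, so there are finitely many such profiles up to shifts of $\sigma$.

For large $T$ and all small $(t,s)$, the roots with profile near the triangle therefore form a union of components $U$. Let $J(s)$ be the mean of its contribution over a circle $|t|=t_0$. It is holomorphic near $s=0$. By the proof of Lemma 2, for generic or equal nonzero twists it is the contribution of $U$ at $t=0$. Section 4.1 then gives $J(0)=J_{\omega,\nu}$.

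*Step 2: only the corners matter.* Fix a generic polydisc of twists with $|s_i|\le\epsilon$, together with its rotations by a common phase. Take $t_0\le\epsilon$ small in terms of it, and let $|t|\le t_0$.

By the pigeonhole principle, the eigenvalues fall into groups whose diameter plus $t_0$ is at most $t_0^{c(N)}$ times their separation. By (2.4), each group is charged and satisfies $\alpha\wedge\mathsf a=0$ in the limit. Only finitely many positions on the triangle allow this. So $U$ splits, uniformly in $t$, into a part $U_1$ with all eigenvalues near corners and a remainder $U_2$.

At $t=0$ and large $T$, the set $U_2$ is empty. Away from a corner the total charge is zero, so some cluster there has $\mathsf a\in-\mathbb R_+\alpha$. It is outward or a singleton. The descent (2.5) ends in a singleton whose charge has the same direction. This places $\mathsf a$ at a corner, a contradiction.

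As $t\to0$, the roots in $U_2$ therefore collapse, and they contribute $o(1)$. By the maximum principle, $|J(s)|$ is bounded by the contribution of $U_1$ on $|t|=t_0$.

*Step 3: the estimate.* On the vertical ray $\operatorname{Re}\omega_0=0$, so $B$ and $\tilde B$ are bounded. By (2.3), the part of $\log|Z|$ linear in $T$ is

$$\frac T2\sum_i\mathsf a_0(\sigma_i)=-\nu\mathsf MT,$$

up to $O(\epsilon T)$. Apart from its cancelled poles, $F$ contributes $e^{O(\epsilon T)}$.

In $U_1$, exactly $k$ eigenvalues are displaced by $+\delta$ from the coset positions, and $k$ by $-\delta$. For these, the linear part of $\log|Q_i|$ is $\mp3\mathsf MT$. Reweighting them by $\kappa_i=\pm\kappa$ gives

$$\log\|\Omega\|_{L^2(U_1)}\le-(\nu+6\kappa k)\mathsf MT+O(\epsilon T).$$

Averaging over the common phase of the twists gives the same bound for $J(0)$. Let $\epsilon\to0$ and then $\kappa\to\frac13$. ∎

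### 5.2 From the rational points to finite τ

Lemma 3 is sharp but not uniform in $N$, whereas (1.1) is uniform but not sharp. The next lemma combines them. Write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/4}$.

**Lemma 4.** *Let $\mathcal G$ be smooth on $\mathbb C$, of at most exponential growth, and zero for $\operatorname{Im}\zeta\le0$. Suppose that $\log|\mathcal G(iy)|\le o(y)$ and $|\bar\partial\mathcal G|\le e^{X\langle\zeta\rangle}$, with $X\ge1$. Then $|\mathcal G|\le e^{CX\langle\zeta\rangle}$ with $C$ absolute.*

*Proof.* Put $W=\exp(-10X\sqrt{1-i\zeta})$. The Cauchy transform of $W\bar\partial\mathcal G$ is bounded by an absolute constant. Subtracting it from $W\mathcal G$ leaves an entire function of exponential type. This function is bounded on $\mathbb R$ and grows subexponentially on $i\mathbb R_+$. By Phragmén–Lindelöf, its bound on $\mathbb R$ holds in the upper half-plane. ∎

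**The case $n\equiv1\bmod 3$.** Define the harmonic function

$$\mathcal E_{\omega,\nu}=\frac\pi{27m}\operatorname{Im}\Big[8N^2\omega+\frac{6\nu M}\omega+\frac{\nu^2}{\omega^2}\Big].$$

Its three terms are $c_0N^2$, $-\frac{2\pi}9MY$ and the main term of (4.3).

Put $\zeta=-1/(m\omega)$, so that $Y=\nu\operatorname{Im}\zeta$. Divide $J_{\omega,\nu}$ by a holomorphic function of modulus $e^{\mathcal E_{\omega,\nu}}$. Multiply by a cutoff that rises from 0 to 1 as $Y/(\sqrt N\langle\zeta\rangle)$ goes from 1 to 2.

In the transition region, both $\log R_\Lambda$ and the error in (4.3) are $O_m(\sqrt N\langle\zeta\rangle)$. By (1.1) and Lemma 3, Lemma 4 applies with $X=C_mN^{3/2}$.

For $\omega=\tau+1$ and $k\ge1$ we use (4.5) instead. In the transition region $\log|b(\tilde x)|=O(\sqrt N)$, so $X=Ck\sqrt N$ suffices. On compact sets of $\tau$, with $\nu/N$ bounded below, we conclude that

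$$\log|J_{\omega,\nu}|\le\mathcal E_{\omega,\nu}+\begin{cases}O(N^{3/2})&\text{in general},\\ O(k\sqrt N)&\text{for }\omega=\tau+1,\ k\ge1.\end{cases}\tag{5.1}$$

**The case $3\mid n$.** Here we bound the sum of the terms rather than each one. Let $\omega_0=m\tau+n$ be primitive in $L$, and put $\zeta=-1/(m\omega_0)$. For each $\Lambda$, compute $Y$ from the least multiple of $\omega_0$ in $\Lambda^\perp$. Let $\Sigma_{\omega_0}$ be the sum of all the $J_\Lambda$, each multiplied by the cutoff above.

Far up the imaginary $\zeta$-axis, $\Sigma_{\omega_0}=\mathcal I_N$. There $x$ tends radially to a root of unity of order prime to 3. The single-letter index

$$1-\frac{(1-x)(1+x)^3}{(1+x+x^2)^2},$$

evaluated at $x^l$, is then $O(|x|^l)$ uniformly in $l$. So $\mathcal I_N$ grows at most polynomially in $\zeta$. Lemma 4, applied to $x^{4N^2/9}\Sigma_{\omega_0}$, gives on compact sets

$$\log|\Sigma_{\omega_0}|\le c_0N^2+O(N^{3/2}).\tag{5.2}$$

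## 6 The competition among the contributions

We now prove Theorem 2.

### 6.1 The contour

Write $d_N(\ell)=\frac13\int\mathcal I_Nx^{-\ell}d\tau$, over a segment of length 3 on the line $\tau_2=\epsilon$. The constant $\epsilon$ is small in terms of the range of $\ell/N^2$, and $N$ is large in terms of $\epsilon$.

Call $\Lambda$ *major* at $\tau$ if $\nu\ge\epsilon^2N$ and the shortest vector $\omega\in\Lambda^\perp$ has $|\omega|<1$. In that case $1\le|m|\le1/\epsilon$.

Every other $\Lambda$ has $Y_\Lambda\le\epsilon N$ and $\mathcal B_\Lambda\le CY_\Lambda\nu/|\omega|\le C\epsilon N^2$. By (1.1), these terms contribute $e^{O(\epsilon N^2)}$.

Suppose that a major term has $3\mid n$, and write $\omega=p\omega_0$. Since $p\mid\nu$ and $3\nmid\nu$, the vector $\omega_0$ is of the type treated in (5.2). The major terms belonging to $\omega_0$ differ from $\Sigma_{\omega_0}$ only by terms that are not major. Together they also contribute $e^{O(\epsilon N^2)}$.

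What remains is the sum of the integrals $\frac13\int_{|\omega|<1}J_{\omega,\nu}x^{-\ell}d\tau$ with $n\equiv1\bmod3$. Here $n$ is taken modulo $3m$, by the periodicity $\tau\to\tau+3$. The terms with $m<0$ are the complex conjugates of those with $m>0$.

### 6.2 Two saddles dominate

Let $m>0$ and $w=M\omega/\nu$. Since $M=(2N+\nu)/3$, the arithmetic–geometric mean inequality gives $N^2\nu\le M^3$. Therefore

$$\mathcal E_{\omega,\nu}-\ell\log|x|=\frac{\pi M^2}{27m}\operatorname{Im}\Big[8\Big(1+\frac{9\ell}{4N^2}\Big)\frac{N^2\nu}{M^3}w+\frac6w+\frac1{w^2}\Big]\le\frac{\pi M^2}{27m}\operatorname{Im}\mathcal F(w).$$

This step uses the full strength of Lemma 3, and it is why arbitrarily small values of $\ell/N^2$ are allowed.

Replace the part of each segment with $|w|<|w_*|$ by the arc $|w|=|w_*|$ above it. This stays within $|\omega|<1$, because $|w_*|<\frac12$ and $\nu\le M$.

On the semicircle $w=|w_*|e^{i\phi}$ we have $\operatorname{Im}\mathcal F=\sin\phi\,(c-c'\cos\phi)$ with $c'>0$. Such a function has at most one critical point with a positive value, and that point is a nondegenerate global maximum. It is therefore $w_*$.

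On the remaining horizontal pieces, the term linear in $w$ contributes $O(\epsilon N^2)$. By the maximum principle, $\operatorname{Im}(6/w+1/w^2)$ is at most its maximum on the closed semicircle. That maximum is strictly less than $\operatorname{Im}\mathcal F(w_*)$. For small $\epsilon$, these pieces and the errors of section 6.1 are $O(e^{S-cN^2})$.

By (5.1), the arcs with $m\ge2$ contribute at most $e^{S/2+o(N^2)}$. Those with $m=1$ and $k\ge1$ contribute at most

$$\sum_{1\le k<N/3}\exp\Big((1-k/N)^2S+O(k\sqrt N)\Big)=O(e^{S-cN}).$$

Only $m=1$, $k=0$ and its conjugate are left. These are the saddles called $(1,0)$ and $(1,1)$ in [1]. Insert (4.4) and apply Laplace's method at $w_*$, using $\mathcal F''(w)=6(2w+1)/w^4$. The Gaussian integral has modulus

$$\frac N3\,\frac{e^S}{|w_*\,b(\tilde x_*)^2|}\sqrt{\frac{54}{N^2|\mathcal F''(w_*)|}}=\frac{|w_*|\,e^S}{|b(\tilde x_*)|^2\sqrt{|2w_*+1|}},$$

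and the relative error is $O(N^{-2})$. Collecting the constant phases in $\phi_N$ gives Theorem 2.

For $SU(N)$, the extra factor $1/\mathcal I_1$ is holomorphic and independent of $N$. It is bounded on all the contours used, so the same argument applies. ∎
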